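\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\dv}{div}

\title[On the rationality of two Hilbert modular threefolds]{On the rationality of the Hilbert modular threefolds of discriminant 49 and 81}
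\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Hilbert modular variety parametrizes abelian varieties with real multiplication. We prove that the Hilbert modular threefolds of the two totally real cubic fields of smallest discriminant, $49$ and $81$, are rational over $\QQ$. The main point is that a Prym map identifies them birationally with the moduli spaces of \'etale cyclic covers of genus two curves of degree $7$ and $9$, which we parametrize explicitly. We also determine exactly when the Prym map for \'etale cyclic covers of odd degree of hyperelliptic curves is injective.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the birational type of two Hilbert modular threefolds. For $d\in\{7,9\}$, let $\zeta$ be a primitive $d$-th root of unity, and set
\[
\beta=\zeta+\zeta^{-1},\qquad F=\QQ(\beta),\qquad \OO=\ZZ[\beta].
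\]
The field $F$ has discriminant $d^2$, and these are the two smallest discriminants of totally real cubic fields. We denote by $\cH_d$ the coarse moduli space, over $\QQ$, of principally polarized abelian threefolds with real multiplication by $\OO$. It is a model of the \emph{Hilbert modular threefold} $\operatorname{SL}_2(\OO)\backslash\mathfrak{H}^3$.

The rational Hilbert modular surfaces were classified by Hirzebruch, Van de Ven and Zagier, see \cite[Chapter VII]{vdG}. In dimension three, most results say that a Hilbert modular variety is not rational: we refer to Logan \cite{Lo} for the state of the art and for the earlier work of Kn\"oller, Thomas--Vasquez and Grundman. Borisov and Gunnells \cite{BG} have studied a level cover of $\cH_7$ in detail. On the constructive side, Mestre \cite{Me} found two-dimensional families of Jacobians with real multiplication by these fields. Ellenberg \cite{El} obtained from dihedral covers a three-dimensional family for $d=7$, which was made explicit in \cite{H+}. The unirationality of $\cH_7$ goes back, to our knowledge, to unpublished work of Elkies and Harris; see the discussion in \cite{Lo}. We are not aware of any Hilbert modular variety of dimension at least three that has been proved to be rational.

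\begin{thmA}
The Hilbert modular threefolds $\cH_7$ and $\cH_9$ are rational over $\QQ$. More precisely, for $d=7,9$ there is a dense open subset $U\subset\Af^3_\QQ$ carrying a principally polarized abelian scheme with real multiplication by $\OO$, whose classifying map $U\to\cH_d$ is an open immersion. The image of $\cH_d$ in $\mathcal{A}_3$ is also rational over $\QQ$.
\end{thmA}

The abelian scheme comes from covers of curves. Let $\cC_d$ be the moduli space of pairs $(C,\sigma)$, where $C$ is a smooth connected projective curve and $\sigma$ generates a free action of $\ZZ/d\ZZ$ whose quotient $D$ has genus two. The hyperelliptic involution of $D$ lifts to an involution $j$ of $C$. Set $m=1$ if $d=7$ and $m=3$ if $d=9$. Then
\begin{equation}\label{eq:B}
B(C,\sigma)=(1+j)(\sigma^m-\sigma^{-m})\,JC
\end{equation}
is an abelian threefold inside the Prym variety of $C\to D$, and $\OO$ acts on it through $\beta\mapsto\sigma+\sigma^{-1}$. This gives a \emph{Prym map} $\Pr_d\colon\cC_d\to\cH_d$.

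\begin{thmB}
For $d=7$ and $d=9$, the Prym map $\Pr_d\colon\cC_d\to\cH_d$ is birational.
\end{thmB}

For $d=7$ there is a second argument, which also settles the Prym--Torelli problem for all cyclic covers of odd degree of hyperelliptic curves. Here the Prym variety of $C\to D$ is the usual one, $P=\ker(\Nm\colon JC\to JD)^0$, polarized by the restriction $\Xi$ of the theta divisor.

\begin{thmC}
Let $g\geq2$ and let $d\geq3$ be odd. The map $[C\to D]\mapsto(P,\Xi)$ is injective on connected \'etale cyclic covers of degree $d$ of complex hyperelliptic curves of genus $g$ if and only if $(d-2)(g-1)\geq5$.
\end{thmC}

Much of Theorem C was known. After the generic results of \cite{NOPS}, Bor\'owka, Naranjo, Ortega and Shatsila \cite{BNOS} proved injectivity when $d$ is not a prime power, and generic injectivity for proper prime powers. Shatsila \cite{Sh} treated $d=3$ and the primes $d\geq5$ with $(d-1)(g-1)\geq7$. The new cases are the proper prime powers and $(g,d)=(2,7)$.

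The last case contradicts a published statement: according to Lange and Ortega \cite[Theorem 1.1]{LO}, the Prym map for $(g,d)=(2,7)$ has degree $10$. That number is obtained by adding local degrees along a special fibre, and we have not located the step at which the computation fails. Our two proofs that the degree is one are independent of each other and of \cite{LO}.

To prove Theorem B, we compute the degree at a maximally degenerate point, following a principle that goes back to Friedman and Smith \cite{FS}. The valuations of the periods of $B(C,\sigma)$ are read off from the dual graph of the stable reduction, and each graph contributes a simplicial cone in $F\otimes\RR$, of the kind used in \cite{TV} to resolve the cusps. These cones are unimodular, and they do not overlap near the element $2-\beta$, because its norm is less than $8$. Theorem A then follows from explicit parametrizations of genus two curves with a torsion point of order $7$ or $9$. For Theorem C, we embed $C$ as a curve of negative self-intersection in a surface that can be recovered from the Prym variety.

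\section{Background}

All fields have characteristic zero. Until Section \ref{sec:hyp} we assume that $d\in\{7,9\}$.

\subsection{The two cubic fields}
For $k\in\ZZ/d\ZZ$ we write
\[
\beta_k=\zeta^k+\zeta^{-k},\qquad \pi_k=2-\beta_k=(1-\zeta^k)(1-\zeta^{-k}),\qquad \pi=\pi_1 .
\]
The group $\Delta=(\ZZ/d\ZZ)^\times/\{\pm1\}\cong\Gal(F/\QQ)$ has order three and is represented by $1,2,4$. The conjugates $\pi_1,\pi_2,\pi_4$ of $\pi$ are totally positive and their ratios are units. Their minimal polynomial is $x^3-7x^2+14x-7$ for $d=7$, and $x^3-6x^2+9x-3$ for $d=9$. Hence
\begin{equation}\label{eq:pi}
\Nm(\pi)\in\{7,3\},\qquad \pi_1^{-1}+\pi_2^{-1}+\pi_4^{-1}\in\ZZ .
\end{equation}
The different of $F$ is $(\pi^2)$ for $d=7$ and $(\pi^4)$ for $d=9$. Setting
\[
\psi=\zeta^m-\zeta^{-m},\qquad \kappa=\psi\,(\zeta^{-1}-\zeta)/d\in F,
\]
we see that $\kappa$ generates the inverse different in both cases.

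Both fields have narrow class number one. Therefore, over an algebraically closed field, an abelian threefold $B$ with a ring homomorphism $\OO\to\End(B)$ has an $\OO$-linear principal polarization, unique up to isomorphism, and every $\OO$-linear polarization is a multiple of it by a totally positive element of $\OO$; see \cite[\S1]{Ra} and \cite[Chapter X]{vdG}. Thus the geometric points of $\cH_d$ are the isomorphism classes of abelian threefolds with an action of $\OO$. The variety $\cH_d$ is geometrically irreducible of dimension three.

\subsection{Cyclic covers and the Prym map}\label{sec:covers}
Let $f\colon C\to D$ be a connected \'etale cyclic cover of odd degree of a hyperelliptic curve, and let $\sigma$ generate its group. The hyperelliptic involution acts as $-1$ on $H_1(D)$, so that it lifts to an automorphism $j$ with $j\sigma j^{-1}=\sigma^{-1}$. Since the degree is odd, $j$ is an involution with exactly one fixed point over each Weierstrass point, and any two lifts are conjugate by a power of $\sigma$. The cover $C\to\PP^1$ is Galois, with dihedral group $\langle\sigma,j\rangle$.

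Now let $(C,\sigma)\in\cC_d$. By Riemann--Roch, every nontrivial character of $\langle\sigma\rangle$ occurs once in $H^0(C,\omega_C)$. The element $\sigma^m-\sigma^{-m}$ is nonzero exactly on the six faithful characters, and $j$ exchanges these in pairs. So \eqref{eq:B} is an abelian threefold on which $\OO$ acts, and its isomorphism class does not depend on $j$. The construction works in families, and $\Pr_d$ is a morphism defined over $\QQ$.

Let $\cR_{2,d}$ be the coarse moduli space over $\QQ$ of pairs $(D,\eta)$, where $D$ has genus two and $\eta\in JD$ has order exactly $d$. It has dimension three, and it is geometrically irreducible because $\operatorname{Sp}_4(\ZZ)$ is transitive on the elements of order $d$ of $(\ZZ/d\ZZ)^4$. The group $\Delta$ acts on $\cR_{2,d}$ by $\eta\mapsto a\eta$, and on $\cC_d$ by changing the generator $\sigma$. Sending $(C,\sigma)$ to the $\zeta$-eigensheaf of $f_*\mathcal{O}_C$ identifies the two spaces over $\QQ(\zeta)$. Another choice of $\zeta$ changes this identification by an element of $\Delta$. Hence $\cC_d$ is the twist of $\cR_{2,d}$ by a homomorphism $\Gal(\QQ(\zeta)/\QQ)\to\Delta$.

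We will also use that the stack of pairs $(C,\sigma)$ is open and dense in the smooth proper Deligne--Mumford stack of admissible $\ZZ/d\ZZ$-covers of stable curves of genus two \cite{ACV}. Such covers are \'etale away from the nodes.

\subsection{Periods over a valued field}\label{sec:periods}
Let $\Omega$ be an algebraically closed field containing $\CC$, complete for a nontrivial valuation $\val\colon\Omega^\times\to\RR$ which is trivial on $\CC$. We recall the uniformization theory of \cite{BoL}. An abelian variety $A$ over $\Omega$ is the analytic quotient of a semiabelian variety by a lattice $\Lambda(A)$. If $M(A)$ is the character lattice of the toric part, there is a nondegenerate pairing
\[
\langle\ ,\ \rangle\colon\Lambda(A)\times M(A)\longrightarrow\RR .
\]
We denote by $V(A)\subset\RR$ the group generated by its values. The functor $\Lambda$ is covariant, the functor $M$ is contravariant, and the two maps induced by a homomorphism are adjoint. For an abelian subvariety $A'\subset A$, the map $\Lambda(A')\to\Lambda(A)$ is injective. The map $M(A)\to M(A')$ is surjective, since the map of tori is injective on torsion points. One calls $A$ \emph{totally degenerate} if the semiabelian variety is a torus, and then $\langle\lambda,\mu\rangle=\val\mu(\lambda)$.

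Suppose that $A=JC$, and let $\widetilde\Gamma$ be the dual graph of the stable reduction of $C$. An edge $e$, corresponding to a node $xy=t_e$, has length $\ell_e=\val(t_e)$. Both lattices are then canonically identified with $H_1(\widetilde\Gamma,\ZZ)$, and the pairing is
\begin{equation}\label{eq:pairing}
\Big\langle\sum a_e\,e,\ \sum b_e\,e\Big\rangle=\sum\ell_e\,a_eb_e ;
\end{equation}
see \cite{BR}.

Finally, let $B$ be a totally degenerate abelian threefold with an action of $\OO$. The $\OO$-modules $\Lambda(B)$ and $M(B)$ are free of rank one. If $\lambda_0,\mu_0$ are generators, there is a unique $\tau\in F\otimes\RR$ such that
\begin{equation}\label{eq:tau}
\langle x\lambda_0,y\mu_0\rangle=\Tr_{F/\QQ}(\kappa\,xy\,\tau)\qquad\text{for all }x,y\in\OO .
\end{equation}
Up to multiplication by $\OO^\times$, this element depends only on the point $[B]\in\cH_d(\Omega)$. We denote it by $\tau(B)$.

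\begin{lemma}\label{lem:descent}
If the point $[B]$ is defined over a subfield $L_0$ with $\CC\subset L_0\subset\Omega$, then $V(B)\subset\val(L_0^\times)$.
\end{lemma}

\begin{proof}
Completion does not change the value group, so we may assume that $L_0$ is complete. The variety $B$, its action of $\OO$ and its uniformization by a split torus are defined over a finite Galois extension $L'$ of $L_0$. Let $\gamma\in\Gal(L'/L_0)$. Since $\gamma$ preserves the valuation, the periods of the conjugate $B^\gamma$ are the elements $\gamma(\mu(\lambda))$. By assumption $B^\gamma\cong B$ over $\Omega$, compatibly with $\OO$. Hence there are $u,u'\in\OO^\times$ such that
\[
\gamma(\mu(\lambda))=(u'\mu)(u\lambda)=\mu(uu'\lambda)\qquad\text{for all }\lambda\in\Lambda(B),\ \mu\in M(B).
\]
Taking valuations and using nondegeneracy, we get $uu'=1$. So all periods $\mu(\lambda)$ belong to $L_0$.
\end{proof}

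\section{The degree of the Prym map}

In this section we prove Theorem B. Let $(C,\sigma)\in\cC_d(\Omega)$. The cover extends to an admissible cover of stable models, and the dual graphs $\widetilde\Gamma$ of $C$ and $\Gamma$ of $D$ satisfy $\Gamma=\widetilde\Gamma/\langle\sigma\rangle$. We say that the cover has \emph{free reduction} if $\Gamma$ has three edges and $\langle\sigma\rangle$ acts freely on $\widetilde\Gamma$.

In this case $\Gamma$ is a trivalent graph of genus two, and $\widetilde\Gamma\to\Gamma$ is a topological cover which preserves lengths. It is given by a surjection $\rho\colon H_1(\Gamma,\ZZ)\to\ZZ/d\ZZ$. We call such a pair $(\Gamma,\rho)$ a \emph{marked graph}. Put $R=\ZZ[\sigma]/(\sigma^d-1)$. After lifting the vertices and the oriented edges of $\Gamma$, the chain complex of $\widetilde\Gamma$ becomes $R^3\to R^2$. Substituting $\sigma=\zeta$, we obtain a map $\ZZ[\zeta]^3\to\ZZ[\zeta]^2$. Its kernel is free of rank one, with the following generator $c$.

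If $\Gamma$ is the \emph{theta graph}, with three edges from $v$ to $v'$, the lifted edges have boundaries $\sigma^{a_i}v'-v$, and
\begin{equation}\label{eq:ctheta}
(1-\zeta)\,c=(\zeta^{a_2}-\zeta^{a_3},\ \zeta^{a_3}-\zeta^{a_1},\ \zeta^{a_1}-\zeta^{a_2}).
\end{equation}
If $\Gamma$ is the \emph{dumbbell}, with two loops and a bridge, we can take the boundaries to be $(\sigma^a-1)v$, $(\sigma^b-1)v'$ and $v'-v$, and
\begin{equation}\label{eq:cdumb}
(1-\zeta)\,c=\big(\zeta^b-1,\ 1-\zeta^a,\ (\zeta^a-1)(\zeta^b-1)\big).
\end{equation}
Since $\rho$ is surjective and $d$ is a prime power, in both cases the coordinate of $c$ at some nonseparating edge is a unit. In particular $c$ is indeed a generator. We define the \emph{weights} of the marked graph as
\[
w_e=c_e\overline{c_e}\in\OO .
\]
They are well defined up to a common totally positive unit.

\begin{proposition}\label{prop:tau}
Let $(C,\sigma)\in\cC_d(\Omega)$ and $B=B(C,\sigma)$.
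\begin{enumerate}
\item If $V(B)$ has rank three, then the cover has free reduction.
\item If the cover has free reduction, then $B$ is totally degenerate and
\[
\tau(B)=\ell_1w_1+\ell_2w_2+\ell_3w_3,
\]
where the $\ell_e$ are the lengths of the edges of $\Gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $H=H_1(\widetilde\Gamma,\ZZ)$. Let $\epsilon_0\in R_\QQ$ be the idempotent of the factor $\QQ(\zeta)$, and put $\epsilon=\epsilon_0(1+j)/2$. Both are self-adjoint for \eqref{eq:pairing}, and $B$ is the image of a multiple of $\epsilon$. By Section \ref{sec:periods} we have
\begin{equation}\label{eq:lattices}
(1+j)(\sigma^m-\sigma^{-m})H\subset\Lambda(B)\subset H\cap\epsilon H_\QQ,\qquad M(B)=\epsilon H,
\end{equation}
and the pairing of $B$ is the restriction of \eqref{eq:pairing}.

(1) A cycle in $\epsilon_0H_\QQ$ has coefficient zero on every edge with nontrivial stabilizer in $\langle\sigma\rangle$. So $V(B)$ lies in the group generated by the lengths of the edges with trivial stabilizer. Lengths are constant on orbits, and a stable curve of genus two has at most three nodes. Hence there are exactly three orbits of edges, all of them free. The reduction of $D$ then has only rational components, and the cover of special fibres is \'etale. It is therefore trivial over the normalization of each component, which means that the action on vertices is free as well.

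(2) We identify $\epsilon_0R_\QQ^3$ with $\QQ(\zeta)^3$, so that $\epsilon_0$ is the substitution $\sigma=\zeta$. The graph $\Gamma$ is homotopy equivalent to a wedge of two circles on which $\rho$ takes the values $1$ and $0$. So the chain complex of $\widetilde\Gamma$ is homotopy equivalent over $R$ to $R^2\to R$, $(x,y)\mapsto(\sigma-1)x$. For this complex, every cycle with coefficients in $\ZZ[\zeta]$ lifts to a cycle with coefficients in $R$. Moreover $R\cap\epsilon_0R_\QQ=(\sigma^m-1)R=(\sigma^m-\sigma^{-m})R$. These two facts give
\[
\epsilon_0H=\ZZ[\zeta]\,c,\qquad H\cap\epsilon_0H_\QQ=\psi\,\ZZ[\zeta]\,c=(\sigma^m-\sigma^{-m})H .
\]

Next we compute the action of $j$, which is semilinear for complex conjugation. Rescale $c$ by a unit so that $c_e=1$ for a nonseparating edge $e$. The hyperelliptic involution acts as $-1$ on $H_1(\Gamma,\ZZ)$, so it reverses $e$. Thus $j$ sends the lift of $e$ to $-\sigma^k$ times itself for some $k$, and $jc=-\zeta^kc$. As $d$ is odd, we can multiply $c$ by a power of $\zeta$ and assume that $jc=-c$. Then
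\[
j(\psi zc)=\psi\bar zc,\qquad \epsilon(zc)=\tfrac12(z-\bar z)c\qquad\text{for } z\in\ZZ[\zeta].
\]
The trace $\ZZ[\zeta]\to\OO$ is surjective, because $\beta$ is a unit. So both bounds for $\Lambda(B)$ in \eqref{eq:lattices} are equal to $\OO\psi c$. Since $\ZZ[\zeta]=\OO\oplus\OO\zeta$, the module $M(B)$ is generated by $\epsilon(\zeta c)$.

The standard scalar product of $R_\QQ$ restricts on $\QQ(\zeta)$ to $\frac1d\Tr(z\bar z')$. For $x,y\in\OO$ we conclude that
\[
\langle x\psi c,\ y\,\epsilon(\zeta c)\rangle
=\frac1d\sum_e\ell_e\Tr_{\QQ(\zeta)/\QQ}(xy\,\psi\zeta^{-1}w_e)
=\sum_e\ell_e\Tr_{F/\QQ}(\kappa\,xy\,w_e).
\]
Comparing with \eqref{eq:tau} proves the claim.
\end{proof}

We call a marked graph \emph{nondegenerate} if its weights are linearly independent over $\QQ$. For $a\in\{1,2,4\}$, let $\Gamma_a$ be the dumbbell with monodromy $a$ and $2a$ on its two loops.

\begin{lemma}\label{lem:graphs}
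A nondegenerate marked graph is of one of the following types, for some $a\in\{1,2,4\}$:
\begin{enumerate}
\item a theta graph with weights $\big(1,\ 2+\beta_a,\ (1+\beta_a)^2\big)$, each of norm $1$ or $9$;
\item the dumbbell $\Gamma_a$, with weights $(\pi/\pi_a,\ \pi/\pi_{2a},\ \pi)$.
\end{enumerate}
In both cases the weights form a $\ZZ$-basis of $\OO$.
\end{lemma}

\begin{proof}
By \eqref{eq:ctheta}, the weights of a theta graph are $\pi_{k_i}/\pi$ with $k_1+k_2+k_3=0$. The $k_i$ must be nonzero and distinct up to sign. For $d=7$ they are $\pm1,\pm2,\pm3$. For $d=9$ they cannot all be units, since $\pm1\pm2\pm4\not\equiv0$. So in both cases they are $\pm a,\pm2a,\pm3a$ for a unit $a$. Now $\pi_{2a}/\pi_a=2+\beta_a$ is a unit, and $\pi_{3a}/\pi_a=(1+\beta_a)^2$ is a unit for $d=7$ and equals $3/\pi_a$ for $d=9$. This gives (1).

By \eqref{eq:cdumb}, the weights of a dumbbell are $(\pi_b,\pi_a,\pi_a\pi_b)/\pi$. They can be independent only if $\pi_a$ and $\pi_b$ are irrational and distinct, that is, if $a$ and $b$ are distinct elements of $\Delta$. After exchanging and reversing the loops we may assume that $b=2a$. Multiplying by the unit $\pi^2/\pi_a\pi_b$ gives (2). Multiplying instead by $\pi/\pi_a$ gives $(2+\beta_a,\,1,\,4-\beta_a^2)$.

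The last assertion now follows from $\OO=\ZZ\oplus\ZZ\beta_a\oplus\ZZ\beta_a^2$.
\end{proof}

The next lemma says that a dumbbell with a long bridge can be recognized from $\tau$.

\begin{lemma}\label{lem:cones}
Let $\ell_1,\ell_2,\ell_3>0$ with $\ell_1/\ell_3$ and $\ell_2/\ell_3$ sufficiently small, and put
\[
\tau=\ell_1\frac{\pi}{\pi_1}+\ell_2\frac{\pi}{\pi_2}+\ell_3\pi .
\]
Suppose that $\tau=u\sum\ell'_ew'_e$, where $u\in\OO^\times$, the $\ell'_e$ are positive and $(w'_e)$ is one of the triples of Lemma \ref{lem:graphs}. Then the triple is that of $\Gamma_1$, and $\ell'_e=\ell_e$ for all $e$.
\end{lemma}

\begin{proof}
The unit $u$ is totally positive. Consider the closed cones $uS\subset F\otimes\RR$, where $S$ is spanned by one of the finitely many triples and $u$ runs over the totally positive units. On $S\setminus\{0\}$ the ratios of the three real embeddings are bounded. So if $uS$ meets a given compact set of totally positive elements, the ratios of the conjugates of $u$ are bounded, and this leaves finitely many $u$. It follows that $\pi$ has a neighbourhood which meets only those cones that contain $\pi$. We require $\tau/\ell_3$ to lie in this neighbourhood.

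Then $\pi$ lies in the cone spanned by the $uw'_e$. As these form a $\ZZ$-basis of $\OO$, we have $\pi=\sum n_e\,uw'_e$ with integers $n_e\geq0$. For totally positive $x,y\in\OO$, the inequality of arithmetic and geometric means gives
\[
\Nm(x+y)\geq8\sqrt{\Nm(x)\Nm(y)}\geq8 .
\]
By \eqref{eq:pi} we must have $\pi=uw'_e$ for some $e$. Comparing norms, the triple is that of some $\Gamma_a$, the edge $e$ is the bridge, and $u=1$.

Now project to the plane $(F\otimes\RR)/\RR\pi$. The images of $\pi/\pi_1,\pi/\pi_2,\pi/\pi_4$ span this plane, and their sum is zero by \eqref{eq:pi}. So the three open cones spanned by two of them are disjoint. Hence $a=1$, and then $\ell'_e=\ell_e$.
\end{proof}

Let $L=\CC(\cC_d)$ be the function field. An embedding $L\hookrightarrow\Omega$ over $\CC$ determines both a point of $\cC_d(\Omega)$ and a valuation of $L$.

\begin{lemma}\label{lem:monomial}
Fix a marked graph with edge lengths $\ell_1,\ell_2,\ell_3$ which are linearly independent over $\QQ$. For a suitable $\Omega$, there is an embedding $L\hookrightarrow\Omega$ whose cover has free reduction with this marked graph and these lengths. All such embeddings induce the same valuation on $L$. Its residue field is $\CC$, and its value group is contained in $\ZZ\ell_1+\ZZ\ell_2+\ZZ\ell_3$.
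\end{lemma}

\begin{proof}
A stable curve with rational components and trivalent dual graph is determined by the graph, functorially in isomorphisms. So the marked graph determines an admissible cover $C_0\to D_0$. This cover is \'etale, and its deformations are those of $D_0$. The strictly henselian local ring $S$ of the stack of admissible covers at this point is therefore regular, with parameters $t_1,t_2,t_3$ such that the nodes have equations $xy=t_e$. The field $L$ is contained in the fraction field of $S$.

For $0\neq s\in S\subset\CC[[t_1,t_2,t_3]]$, let $v(s)$ be the minimum of $\sum n_e\ell_e$ over the monomials $t^n$ occurring in $s$. This is a valuation with residue field $\CC$ and value group $\sum\ZZ\ell_e$. Completing and passing to a completed algebraic closure gives the required embedding.

Conversely, any embedding with the given reduction comes from a local homomorphism from $S$ to the valuation ring of $\Omega$, with $\val(t_e)=\ell_e$. Distinct monomials have distinct valuations, and every element of $S$ is a polynomial in the $t_e$ modulo an arbitrarily high power of the maximal ideal. So the induced valuation is $v$.
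\end{proof}

\begin{proof}[Proof of Theorem B]
It is enough to work over $\CC$. Choose $\ell_1,\ell_2,\ell_3$ as in Lemma \ref{lem:cones} and linearly independent over $\QQ$. Let $L\subset\Omega$ be an embedding given by Lemma \ref{lem:monomial} for $\Gamma_1$ with these lengths. Let $v$ be the induced valuation of $L$, and let $B$ be the abelian threefold of the corresponding cover. Finally, let $L_0\subset L$ be the function field of the closure of the image of $\Pr_d$.

By Proposition \ref{prop:tau}, $\tau(B)$ is the element $\tau$ of Lemma \ref{lem:cones}. The weights form a basis of $\OO$, and $\kappa\OO$ is the dual lattice for the trace. So \eqref{eq:tau} shows that $V(B)=\sum\ZZ\ell_e$. The point $[B]$ is defined over $L_0$, and Lemmas \ref{lem:descent} and \ref{lem:monomial} give
\[
\textstyle\sum\ZZ\ell_e=V(B)\subset v(L_0^\times)\subset v(L^\times)\subset\sum\ZZ\ell_e .
\]
Elements whose valuations are linearly independent over $\QQ$ are algebraically independent over $\CC$. Hence $L_0$ has transcendence degree three, the map $\Pr_d$ is dominant, and $L/L_0$ is finite. Moreover, $L$ and $L_0$ have the same value group and the same residue field. In residue characteristic zero there is no defect, by Ostrowski's theorem, so that their completions coincide.

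The degree $[L:L_0]$ is the sum of the local degrees of the extensions of $v|_{L_0}$ to $L$. It remains to show that $v$ is the only extension. Any extension $v'$ is induced by an $L_0$-embedding $L\hookrightarrow\Omega$. The corresponding cover $(C',\sigma')$ satisfies $B(C',\sigma')\cong B$, compatibly with $\OO$. Since $V(B)$ has rank three, Proposition \ref{prop:tau} shows that this cover has free reduction, and that $\tau=u\sum\ell'_ew'_e$ for a unit $u$. Its marked graph is nondegenerate, since otherwise $V(B)$ would have rank at most two. By Lemmas \ref{lem:graphs} and \ref{lem:cones}, it is $\Gamma_1$ with the lengths $\ell_e$. Then $v'=v$ by Lemma \ref{lem:monomial}.
\end{proof}

\section{The case of discriminant 49}

We now parametrize $\cR_{2,7}$ and $\cR_{2,9}$. A pair $(D,\eta)$ defines a cyclic cover of $JD$, which is an abelian surface with a polarization of type $(1,d)$. So the unirationality of these spaces over $\CC$ already follows from the results of \cite{MS} and \cite{GP} on such surfaces, and for $d=7$ there is an explicit family in \cite{H+}. Because of the twist in Section \ref{sec:covers}, we need a birational parametrization which is defined over $\QQ$ and makes the action of $\Delta$ linear.

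We write a genus two curve as $N(y)=0$, where $N$ is a monic quadratic polynomial in $y$ whose coefficients are binary forms in $x,z$, and $y$ has weight three. These are generators and relation for its canonical ring. If $c$ is a cubic form, then $\dv(y-c)\in|3K_D|$, and its pushforward to $\PP^1$ is the divisor of the sextic $N(c)$. We denote by $\overline E$ the hyperelliptic conjugate of a divisor $E$. Recall that for $0\neq\eta\in JD$ the system $|K_D+\eta|$ consists of a single divisor. The indices $1,2,3$ are read cyclically.

\begin{proposition}\label{prop:seven}
There is a birational map $\Af^3\dashrightarrow\cR_{2,7}$, defined over $\QQ$, under which $\Delta$ acts by cyclic permutation of the coordinates.
\end{proposition}

\begin{proof}
Put $l_1=x$, $l_2=z$, $l_3=-x-z$. For $a\in\Af^3$ with $a_1a_2a_3\neq0,1$, there are unique quadratic forms $q_1,q_2,q_3$ such that
\begin{equation}\label{eq:qseven}
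a_iq_i-q_{i+1}=l_{i-1}l_i .
\end{equation}
They are linearly independent, since the right hand sides are. Define the curve $D_a$ by
\[
N(y)=y^2+hy-q_1q_2q_3=0,\qquad h=q_1l_1+q_2l_2+q_3l_3+l_1l_2l_3 .
\]
Let $U$ be the open set where $h^2+4q_1q_2q_3$ is squarefree and $q_1,q_2,q_3,h$ are pairwise coprime. It contains $a=(-1,-1,-1)$. Indeed, setting $z=1$, there we find the irreducible polynomials
\[
2q_1=x^2+3x+1,\quad 2q_2=x^2-x-1,\quad 2q_3=1-x-x^2,\quad h=x^3+2x^2-x-1,
\]
and $2(h^2+4q_1q_2q_3)=h^2+hn+n^2$ with $n=x^2+x$. This is squarefree, because $h$ and $n$ are coprime and $h+tn$ has discriminant $(t^2+t+7)^2$.

For $a\in U$, let $E_i$ be the divisor $\{q_i=y=0\}$ on $D_a$, and put $\eta_i=[E_i-K_D]$. Since $E_i$ is disjoint from $\overline{E_i}=\{q_i=y+h=0\}$, we have $\eta_i\neq0$. From \eqref{eq:qseven} we get $h-q_il_i=q_{i+1}(l_{i+1}+a_{i+1}l_{i-1})$, and then
\[
N(-q_il_i)=-q_iq_{i+1}\,(l_il_{i+1}+a_{i+1}l_{i-1}l_i+q_{i-1})=-a_ia_{i+1}\,q_i^2q_{i+1}.
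\]
Therefore
\begin{equation}\label{eq:divseven}
\dv(y)=E_1+E_2+E_3,\qquad \dv(y+q_il_i)=2E_i+\overline{E_{i+1}} .
\end{equation}
So $\eta_{i+1}=2\eta_i$, and $\eta_1$ has order $7$. We obtain a morphism $U\to\cR_{2,7}$, $a\mapsto(D_a,\eta_1)$, defined over $\QQ$. The $l_i$ are cyclically permuted by a linear substitution, so that a cyclic shift of the $a_i$ replaces $\eta_1$ with $\eta_2=2\eta_1$.

It remains to show that this morphism is injective, since it is then birational by dimension. An isomorphism $(D_a,\eta_1)\cong(D_{a'},\eta_1')$ takes $E_i$ to $E_i'$. By \eqref{eq:divseven}, the induced isomorphism of canonical rings satisfies
\[
y'\mapsto\gamma y,\qquad q_i'\mapsto t_iq_i,\qquad y'+q_i'l_i\mapsto\gamma(y+q_il_i)
\]
for some nonzero constants $\gamma,t_i$. Hence each $l_i$ is mapped to a multiple of itself. So the substitution in $x,z$ is a scalar, which we may take to be $1$, and then $q_i'=\gamma q_i$. Now \eqref{eq:qseven} gives $\gamma(a_i'q_i-q_{i+1})=a_iq_i-q_{i+1}$, whence $\gamma=1$ and $a'=a$.
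\end{proof}

\section{The case of discriminant 81}

Here we start from the classical equation $y^2-Gy+Q^3=0$ of a genus two curve with a point of order three, see for example \cite{BFT}, and we divide this point by three.

\begin{proposition}\label{prop:nine}
There is a birational map $\Af^3\dashrightarrow\cR_{2,9}$, defined over $\QQ$, under which $\Delta$ acts by cyclic permutation of the coordinates.
\end{proposition}

\begin{proof}
Let $\mathbb{F}$ be the variety of flags in $\PP^2$, each consisting of a point $t$ and a line through it. To a general $s\in\Af^3$ we associate the point $[s]$ and the line joining it to $[1+s_1^{-1}:1+s_2^{-1}:1+s_3^{-1}]$. When $s$ is rescaled, the second point runs once through a line which does not contain $[s]$. So this is a birational map $\Af^3\dashrightarrow\mathbb{F}$. It commutes with permutations of the coordinates, and we may work with $\mathbb{F}$.

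\emph{The family.} Given a general flag, parametrize the line by linear forms $(p_1,p_2,p_3)$ in $x,z$, and put
\[
n_i=p_i-p_{i+1},\qquad a_i=\frac{t_i(t_{i+1}-t_{i-1})}{t_i-t_{i+1}} .
\]
The linear form $\sum a_in_i$ and the cubic form $\sum a_in_ip_{i-1}p_{i+1}$ both vanish at the point $t$. So we can define quadratic forms
\[
Q=\frac{\sum a_in_ip_{i-1}p_{i+1}}{\sum a_in_i},\qquad q_i=Q-p_{i-1}p_{i+1},
\]
and these satisfy
\begin{equation}\label{eq:relation}
a_1n_1q_1+a_2n_2q_2+a_3n_3q_3=0,\qquad q_i-q_{i+1}=p_{i-1}n_i .
\end{equation}
Define the curve $D$ by
\[
N(y)=y^2-Gy+Q^3=0,\qquad G=(p_1+p_2+p_3)Q-p_1p_2p_3 .
\]
Expanding, we find
\begin{equation}\label{eq:Nnine}
N(Qp_i)=Q\,q_{i-1}q_{i+1},\qquad G\equiv Q(p_{i-1}+p_{i+1})\pmod{q_i}.
\end{equation}

Let $U\subset\mathbb{F}$ be the open set where the $t_i$ are nonzero and distinct, $n_1,n_2$ are independent, $\sum a_in_i\neq0$, the sextic $G^2-4Q^3$ is squarefree, and this sextic and $Q,q_1,q_2,q_3$ are pairwise coprime. To see that $U$ is not empty, take $t=(-1,1,3)$ and $p=(-x-2z,\,x,\,3x+z)$. Then $a$ is proportional to $(2,4,3)$, and for $z=1$ we get
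\begin{gather*}
Q=19x^2+22x+8,\qquad G=2(30x^3+27x^2+2x-4),\\
q_1=16x^2+21x+8,\qquad q_2=22x^2+29x+10,\qquad q_3=20x^2+24x+8 .
\end{gather*}
Modulo $7$, the polynomial $G^2/4-Q^3$ is $5x^6+5x^5+3x^4+5x^3+x^2+2x+1$, which is squarefree. The sextic $G^2-4Q^3$ is congruent to $(p_1p_2p_3)^2$ modulo $Q$, and to $Q^2n_{i+1}^2$ modulo $q_i$. So a common zero of two of the five forms would be a zero of some $p_i$ or $n_i$. This is impossible, as the four quadratic forms are positive definite.

\emph{The torsion point.} For a flag in $U$, consider the divisors
\[
E_0=\{Q=y=0\},\qquad E_i=\{q_i=0,\ y=Qp_{i+1}\}\quad(i=1,2,3).
\]
By \eqref{eq:Nnine} we have $\overline{E_i}=\{q_i=0,\ y=Qp_{i-1}\}$ for $i=1,2,3$, and
\begin{equation}\label{eq:divnine}
\dv(y)=3E_0,\qquad\dv(y-Qp_i)=E_0+E_{i+2}+\overline{E_{i+1}} .
\end{equation}
Put $\eta_i=[E_i-K_D]$. Then $\eta_0$ has order three, since $E_0$ is disjoint from its conjugate, and
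\begin{equation}\label{eq:etas}
\eta_1-\eta_2=\eta_2-\eta_3=\eta_0 .
\end{equation}
We claim that $2\eta_1+\eta_2=0$. There is an identity $\sum n_iq_i=p_1(p_1-p_3)n_2+p_3n_1^2$. By \eqref{eq:relation}, the same sum is of the form $An_2q_2-A'n_1q_1$ with constants $A,A'$. Since $n_1$ and $n_2$ are coprime, there is a linear form $l$ such that
\[
l\,n_1=Aq_2-p_1(p_1-p_3),\qquad l\,n_2=A'q_1+p_3n_1 .
\]
Set $c=G-Qp_3+q_1l$. Modulo $q_2$ we have $q_1l\equiv p_3n_1l\equiv-Q(p_1-p_3)$, so that $c\equiv Qp_3$. Write $c=Qp_3+q_2l'$ with $l'$ linear. Modulo $q_1$ we have $c\equiv Qp_2$, hence $q_2l'\equiv Qn_2$ and
\[
q_2\,ll'\equiv Qp_3n_1\equiv-Qq_2 .
\]
Thus $q_1$ divides $Q+ll'$. It follows that
\[
N(c)=N(Qp_3)+(c-Qp_3)(c+Qp_3-G)=q_1q_2(Q+ll')
\]
is a constant multiple of $q_1^2q_2$, and it is nonzero because $D$ is irreducible. The two congruences for $c$ now give $\dv(y-c)=2E_1+E_2$, which proves the claim.

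Together with \eqref{eq:etas}, this shows that $\eta_0=3\eta_1$, $\eta_2=-2\eta_1$ and $\eta_3=4\eta_1$. So $\eta_1$ has order $9$, and we have a morphism $U\to\cR_{2,9}$ defined over $\QQ$. A cyclic shift of the coordinates replaces $\eta_1$ with $\eta_2=-2\eta_1$, so it acts as a generator of $\Delta$.

\emph{Injectivity.} Suppose that two flags give isomorphic pairs. The isomorphism matches the divisors $E_0,\dots,E_3$. By \eqref{eq:divnine}, on canonical rings it satisfies
\[
y'\mapsto\gamma y,\qquad Q'\mapsto\alpha Q,\qquad y'-Q'p_i'\mapsto\gamma(y-Qp_i).
\]
Hence $p_i'\mapsto(\gamma/\alpha)p_i$. So the two lines coincide, and after rescaling we may assume that $p_i'\mapsto p_i$. The image $\alpha Q-p_2p_3$ of $q_1'$ is proportional to $q_1=Q-p_2p_3$, which forces $\alpha=1$. Thus $q_i'\mapsto q_i$ for all $i$. The forms $n_1q_1$ and $n_2q_2$ are independent, since $q_1$ and $q_2$ are coprime. So \eqref{eq:relation} determines $a$ up to a scalar, and then $t$ is determined as the zero of $\sum a_in_i$. The morphism $U\to\cR_{2,9}$ is therefore injective, hence birational.
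\end{proof}

\begin{proof}[Proof of Theorem A]
By Section \ref{sec:covers} and Propositions \ref{prop:seven} and \ref{prop:nine}, the space $\cC_d$ is birational over $\QQ$ to a twist of $\Af^3$ by a cocycle with values in $\operatorname{GL}_3$. By Hilbert's Theorem 90, this twist is again $\Af^3_\QQ$. Theorem B then shows that $\cH_d$ is rational over $\QQ$.

Since all lifts $j$ are conjugate, $\cC_d$ is also the coarse moduli space of triples $(C,\sigma,j)$. If $D$ is general, an automorphism of such a triple lies in the centre of the dihedral group $\langle\sigma,j\rangle$, which is trivial. So there is a universal triple over a dense open subset of $\cC_d$, and \eqref{eq:B} defines an abelian scheme with an action of $\OO$ over this subset. Dividing the polarization induced from $JC$ by a suitable totally positive element of $\OO$ makes it principal. After shrinking, the subset is open both in $\Af^3_\QQ$ and in $\cH_d$.

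Finally, a very general point of $\cH_d$ has endomorphism ring $\OO$ \cite[Theorem 9.9.1]{BL}. So the image of $\cH_d$ in $\mathcal{A}_3$ is birational to $\cH_d/\Gal(F/\QQ)$. Changing the generator $\sigma$ changes the action of $\OO$ on $B(C,\sigma)$ by the corresponding Galois automorphism. The quotient is thus birational to $\cC_d/\Delta=\cR_{2,d}/\Delta$, and so to the quotient of $\Af^3_\QQ$ by cyclic permutations. This is rational, by the classical solution of Noether's problem for $\ZZ/3\ZZ$.
\end{proof}

\section{Covers of hyperelliptic curves}\label{sec:hyp}

In this section we work over $\CC$. Let $f\colon C\to D$ be a connected \'etale cyclic cover of any odd degree $d\geq3$, with $D$ hyperelliptic of genus $g\geq2$. We take $\sigma$ and $j$ as in Section \ref{sec:covers}, and we let $\nu\colon C\to Y=C/\langle j\rangle$ be the quotient map. As $\nu$ is a ramified double cover, $\nu^*$ is injective. It identifies $JY$ with $(1+j)JC=(1+j)P$, and $\Xi$ restricts to twice the principal polarization of $JY$.

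The first lemma is known, see \cite[Proposition 2.1]{BNOS} and the earlier work \cite{Ri}. We include its short proof.

\begin{lemma}\label{lem:dihedral}
The automorphisms of $(P,\Xi)$ which act trivially on the kernel $K(\Xi)$ of the polarization form the dihedral group $\langle\sigma,-j\rangle$ of order $2d$.
\end{lemma}

\begin{proof}
The subvarieties $P$ and $f^*JD$ are complementary in $JC$, and they meet in $K(\Xi)$ \cite[\S12.1]{BL}. So the automorphisms in question are the restrictions of the polarized automorphisms of $JC$ which are the identity on $f^*JD$. Both $\sigma$ and $-j$ are of this kind. Conversely, by Torelli's theorem such an automorphism is $\pm\gamma$ for an automorphism $\gamma$ of $C$. Then $\gamma$ acts by a scalar on $f^*H^0(D,\omega_D)$, so it belongs to $\Gal(C/\PP^1)=\langle\sigma,j\rangle$, and the sign is determined by the action on $f^*JD$. The dihedral group acts faithfully, because $\sigma$ has order $d$ on $P$.
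\end{proof}

As in \cite{NOPS,Sh}, this recovers the curve $Y$ and the endomorphism $\sigma+\sigma^{-1}$ of $JY$. Those papers continue by means of theta-duality. We use intersection theory on $Y\times Y$ instead.

\begin{lemma}\label{lem:negative}
The map $(\nu,\nu\sigma)\colon C\to Y\times Y$ is an embedding. Its image $Z$ is a correspondence of bidegree $(2,2)$ which induces $\sigma+\sigma^{-1}$ on $JY$, and
\[
Z^2=8-2(d-2)(g-1).
\]
\end{lemma}

\begin{proof}
The maps $\nu$ and $\nu\sigma$ are the quotients by $j$ and by $\sigma^{-1}j\sigma=j\sigma^2$. If the map identified two points, or failed to be an immersion, these two involutions would agree at some point. This point would be fixed by $\sigma^2$, which is impossible. The induced endomorphism is $\nu_*\sigma\nu^*$, and $\nu^*\nu_*\sigma\nu^*=(1+j)\sigma\nu^*=(\sigma+\sigma^{-1})\nu^*$.

We have $\deg K_C=2d(g-1)$, and $j$ has $2g+2$ fixed points, so that $2\deg K_Y=2d(g-1)-(2g+2)$. Adjunction gives
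\[
Z^2=\deg K_C-4\deg K_Y=4g+4-2d(g-1),
\]
which is the stated value.
\end{proof}

\begin{proof}[Proof of Theorem C]
Assume that $(d-2)(g-1)\geq5$, and let $(P,\Xi)\cong(P',\Xi')$ be an isomorphism between the Prym varieties of two covers. By Lemma \ref{lem:dihedral}, it carries $\sigma$ to a generator $\sigma'$ of the group of $C'\to D'$, and $j$ to a lift $j'$ of the hyperelliptic involution. It therefore restricts to an isomorphism of principally polarized Jacobians $JY\cong JY'$ which carries $\sigma+\sigma^{-1}$ to $\sigma'+\sigma'^{-1}$. By Torelli's theorem, this isomorphism is induced up to sign by an isomorphism $Y\cong Y'$, which we use to identify the two curves. The sign does not affect the endomorphisms.

The curves $Z,Z'\subset Y\times Y$ now have the same bidegree and induce the same endomorphism of $JY$. Hence they are numerically equivalent \cite[\S11.5]{BL}, and Lemma \ref{lem:negative} gives $Z\cdot Z'=Z^2<0$. As both are irreducible, $Z=Z'$. We get an isomorphism $C\cong C'$ compatible with the two projections. It carries $j$ to $j'$ and $j\sigma^2$ to $j'\sigma'^2$, hence $\langle\sigma\rangle$ to $\langle\sigma'\rangle$. So the two covers are isomorphic.

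The remaining cases are $(g,d)=(2,5)$ and $d=3$, $g\leq5$. In the first one, the differential of the Prym map is nowhere injective \cite[Theorem A]{Ag}, so the general fibre has positive dimension. For $d=3$, the general fibre has positive dimension if $g\leq4$, and it consists of two points if $g=5$; see \cite{AP} and \cite[Theorem 1.2]{Sh}.
\end{proof}

\end{document}
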